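\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{assumption}[lemma]{Assumption}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\FF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\newcommand{\bx}{\mathbf x}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\mean}[1]{[\![\,#1\,]\!]}

\begin{document}
\title{An Inverse Energy Cascade for the Two-Dimensional\\ Stochastic Navier--Stokes Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the two-dimensional Navier--Stokes equations, with ordinary viscosity and with additive white noise acting only at wave numbers of order one, can sustain an inverse energy cascade. We work on a torus of fixed width and length $L\to\infty$, with a noise whose covariance varies slowly along the torus. Under an open condition on this covariance, every stationary solution has a non-vanishing flux of energy to wave numbers of order $1/L$. Its energy density grows like $L^2$, and the third-order law of the inverse cascade holds. For weak noise we compute the flux, with error bounds that are uniform in $L$.

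As an application we treat a noise built from two real Brownian motions, for which the cascade occurs at every viscosity. On a large square torus the same noise, at a smaller amplitude, puts an arbitrarily large share of the energy into the lowest Fourier modes.
\end{abstract}

\section{Introduction}

Two-dimensional fluids that are stirred at small scales tend to develop motions at much larger scales. The effect is seen in soap films, in thin layers of electrolyte and in numerical simulations \cite{BE12}. In Kraichnan's theory \cite{Kr67} the nonlinearity carries energy towards small wave numbers at a constant rate, and in a finite box without friction the energy accumulates in the lowest modes. These two phenomena are called the \emph{inverse cascade} and \emph{condensation}. Our aim is to prove that both occur for stationary solutions of the stochastic Navier--Stokes equations, under assumptions that concern only the noise and the domain.

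A good example to keep in mind is the vorticity equation
\begin{equation}\label{e:example}
d\omega+u\cdot\nabla\omega\,dt=\nu\Delta\omega\,dt+\alpha\,\mathrm{Re}\bigl[(e^{ik\cdot\bx}+e^{ik'\cdot\bx})\,dB\bigr]\;,
\qquad k=(1,1)\;,\quad k'=(1+\tfrac1L,1)\;,
\end{equation}
for $\bx=(x,y)$ in a torus with periods $2\pi L$ and $2\pi$. Here $L$ is an integer and $B=\beta_1+i\beta_2$, with independent standard Brownian motions $\beta_j$. The noise injects energy at the rate $\eps=\alpha^2/2+\cO(1/L)$ per unit area, and it does so at wave numbers close to $\sqrt2$. Write $\FF(K)$ for the mean rate, per unit area, at which the nonlinearity feeds energy into the wave numbers up to $K$ in a stationary state. An inverse cascade is present if $\FF(K)$ stays away from zero when first $L\to\infty$ and then $K\to0$.

Much is known about the existence and uniqueness of stationary measures for such equations \cite{HM06,KS12}, but this theory does not say at which scales the energy is dissipated. Bedrossian, Coti Zelati, Punshon-Smith and Weber \cite{BCPW20} derived the third-order laws predicted in \cite{Be99,Li99,Ya99} from hypotheses of anomalous dissipation. They also showed that the laws of the inverse cascade fail unless some of the dissipation escapes to zero wave number, and Dudley \cite{Du23} gave necessary and sufficient conditions of this type. All these conditions are statements about the unknown solution. This leaves the question of whether there is any noise, acting at a fixed scale, for which dissipation does escape to zero wave number. To our knowledge no example was known, at any viscosity.

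We show that \eqref{e:example} is an example for \emph{every} $\nu>0$ and $\alpha>0$. There are constants $c,n>0$ such that, for all large $L$, every stationary solution satisfies
\begin{equation}\label{e:intro1}
\FF(K)\ge c\qquad\text{for all}\quad n/L\le K<1\;,
\end{equation}
and has a mean energy density of order $L^2$. When $\alpha\nu^{-3/2}$ is small we can be more precise. The vorticity at large scales is then close to $-\frac{\alpha^2}{8\nu^2}\cos(x/L)$, and
\begin{equation}\label{e:intro2}
\FF(K)=\frac{\alpha^4}{128\,\nu^3}\Bigl(1+\cO\bigl((\alpha\nu^{-3/2}+K)^{1/8}\bigr)\Bigr)\qquad\text{for}\quad 1/L\le K\le1/2\;,
\end{equation}
uniformly in $L$.

The mechanism is easy to describe. The two forced modes in \eqref{e:example} share their Brownian motion, so the intensity of the noise varies slowly with $x$. The small eddies therefore exert a slowly varying Reynolds stress, which drives a shear flow. This is the principle of steady streaming \cite{Lh78}. For random forcing, stresses of this kind have been computed within the quasilinear approximation in \cite{BNT13,SY14,WB17}, and the possibility of shaping a mean flow through the forcing is pointed out in \cite{Fr17}. The mathematical difficulty is that $L\to\infty$ while everything else is fixed. The velocity becomes of order $L$, the spectral gap closes like $L^{-2}$, and the Reynolds number of the whole flow diverges. We have no closure and no information on stability.

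Among related rigorous results we mention the condensation bounds of Sznitman and Widmayer \cite{SW26a,SW26b}, which concern Galerkin truncations with additional random stirring, and the work of Nguyen \cite{Ng26} on inverse energy transfer near a self-similar vortex collapse. The transmission of noise from fast to slow modes through a quadratic nonlinearity was analysed in \cite{MTV01,BHP07}, and we use the quadratic corrector of \cite[Section~3]{BHP07}. Those works treat finitely many slow modes. Here the number of slow modes and the size of the slow velocity are both unbounded.

Section~\ref{s:results} contains the assumptions and the main results. In Section~\ref{s:bounds} we derive bounds that are uniform in $L$, and in Section~\ref{s:stress} we average the Reynolds stress. The cascade is established in Section~\ref{s:cascade}. In Section~\ref{s:appl} we return to \eqref{e:example}, first on the long torus and then on the square one.

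\section{Setting, Assumptions and Main Results}\label{s:results}

Let $\T=\R/2\pi\Z$ and, for an integer $L\ge1$, let $D_L=L\T\times\T$. We study
\begin{equation}\label{e:main}
d\omega+u\cdot\nabla\omega\,dt=\Delta\omega\,dt+\sum_jG_j\,d\beta_j\;,\qquad u=\nabla^\perp\Delta^{-1}\omega\;,
\end{equation}
on $D_L$. Here $\nabla^\perp=(-\partial_y,\partial_x)$, the vorticity has mean zero, and the $\beta_j$ are independent standard Brownian motions. A viscosity $\nu$ is reduced to $1$ by passing to $\nu^{-1}\omega(t/\nu)$. This multiplies the $G_j$ by $\nu^{-3/2}$ and the flux by $\nu^{-3}$.

Integrals and $L^p$ norms on tori are always taken with respect to the uniform \emph{probability} measure. We write $\av f$ for the average of $f$ in $y$, and
\[
\mean f=\E\int f
\]
for the average over space and over the stationary ensemble. The projection onto the wave vectors $\xi$ with $|\xi|\le K$ is $P_{\le K}$. Unless stated otherwise, $C$ denotes an absolute constant.

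\begin{assumption}\label{a:1}
For each $L$ there are finitely many $G_j$. They are smooth real functions on $D_L$ with $\av{G_j}=0$.
\end{assumption}

In particular, no wave vector with $|\xi|<1$ is forced. Stationary solutions exist, they are smooth in space, and their Sobolev norms have moments of all orders \cite[Chapter~2]{KS12}. This justifies all uses of It\^o's formula below. We never need uniqueness. The energy balance for $P_{\le K}u$ shows that the flux satisfies
\begin{equation}\label{e:flux}
\FF(K):=-\mean{P_{\le K}u\cdot(u\cdot\nabla u)}=\mean{|P_{\le K}\omega|^2}\;,\qquad 0<K<1\;.
\end{equation}

Let $M=-\frac12\partial_x\partial_y\Delta^{-3}$, which is the Fourier multiplier with symbol $m(\xi)=-\xi_1\xi_2/(2|\xi|^6)$. The noise enters our results only through
\begin{equation}\label{e:QR}
Q_L=\sum_jG_j^2\;,\qquad \sigma^2=\max Q_L\;,\qquad R_L(x)=\sum_j\av{G_j\,MG_j}\;.
\end{equation}
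The function $Q_L$ is the local intensity of the noise. At large scales, $R_L$ is the Reynolds stress that the noise would produce in the absence of the nonlinearity. We ask that these quantities have macroscopic profiles.

\begin{assumption}\label{a:2}
There are continuous functions $q\ge0$ and $R$ on $\T$ such that, uniformly on $D_L$ as $L\to\infty$,
\[
Q_L(x,y)\le q(x/L)+o(1)\;,\qquad R_L(x)=R(x/L)+o(1)\;.
\]
\end{assumption}

Our last assumption says that $R$ is not too close to a constant. It involves the absolute constant $C_0$ of Proposition~\ref{p:rigid}.

\begin{assumption}\label{a:3}
There are $X_1,X_2\in\T$ such that
\[
|R(X_1)-R(X_2)|>C_0\sum_{i=1,2}\bigl(q(X_i)^{3/2}+q(X_i)^2\bigr)\;.
\]
\end{assumption}

\begin{remark}\label{r:ass}
This is an open condition on $(q,R)$, and it places no restriction on the noise away from $X_1$ and $X_2$. Multiplying the noise by $s$ multiplies both $q$ and $R$ by $s^2$. Hence the condition holds for all small $s$ as soon as $R$ is not constant. It holds for \emph{all} $s>0$ if $q$ vanishes somewhere but not everywhere and $|R|\ge c\,q$ for some $c>0$, with $R=0$ where $q=0$. Indeed, it suffices to take $q(X_1)=0$ and $q(X_2)$ small and positive.
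\end{remark}

We can now state our main result.

\begin{theorem}\label{t:main}
Let Assumptions~\ref{a:1}--\ref{a:3} hold. There are $c,n,L_0>0$ such that, for $L\ge L_0$, every stationary solution of \eqref{e:main} satisfies
\[
\mean{|P_{\le n/L}u|^2}\ge cL^2\qquad\text{and}\qquad\FF(K)\ge c\quad\text{for all}\quad n/L\le K<1\;.
\]
\end{theorem}

The energy balance gives $\mean{|u-P_{\le K}u|^2}\le\sigma^2/K^2$. So the share of the mean energy that lies above $K$ tends to zero whenever $KL\to\infty$. In physical space the cascade is detected by the structure function
\[
S_3(\ell)=\frac1{2\pi}\int_{|e|=1}\mean{|\delta_{\ell e}u|^2\,\delta_{\ell e}u\cdot e}\,de\;,\qquad\delta_hu=u(\cdot+h)-u\;.
\]

\begin{corollary}\label{c:third}
Under the same assumptions, every sequence of stationary solutions with $L\to\infty$ has a subsequence with the following property. There are $\eps_*\ge c$ and lengths $\ell_L\to\infty$ such that
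\[
\lim_{\ell_0\to\infty}\ \limsup_{L\to\infty}\ \sup_{\ell_0\le\ell\le\ell_L}\Bigl(\bigl|\FF(1/\ell)-\eps_*\bigr|+\Bigl|\frac{S_3(\ell)}{\ell}-2\eps_*\Bigr|\Bigr)=0\;.
\]
\end{corollary}

\begin{remark}\label{r:square}
A stationary solution on $D_L$, extended periodically in $y$, is a stationary solution on the square torus $(L\T)^2$ with the same flux and the same structure function. Thus square tori also carry stationary solutions with an inverse cascade.
\end{remark}

For weak noise the large scales can be identified. The following bound requires no limit and no macroscopic profile. We write $\bar R_L=\int R_L$.

\begin{theorem}\label{t:weak}
Let Assumption~\ref{a:1} hold with $0<\sigma\le1/2$. For every $L$, every stationary solution of \eqref{e:main} and every $0<K\le1/2$,
\[
\mean{\bigl|P_{\le K}(\omega-R_L+\bar R_L)\bigr|^2}\le C\sigma^4(\sigma+K)^{1/4}\;.
\]
\end{theorem}

The proofs start from the decomposition into slow and fast modes,
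\[
\Omega=\av\omega\;,\qquad\theta=\omega-\Omega\;,\qquad\psi=\Delta^{-1}\theta\;,\qquad u=(0,v)+u'\;,\qquad u'=\nabla^\perp\psi\;.
\]
Here $v=v(t,x)$ and $v_x=\Omega$. The slow velocity is not forced and solves
\begin{equation}\label{e:slow}
\partial_tv=\partial_x(\Omega-\Pi)\;,\qquad\Pi=\av{u_1'u_2'}=-\av{\psi_x\psi_y}\;.
\end{equation}
In a stationary state it follows that
\begin{equation}\label{e:momentum}
\E\bigl(\Omega(x)-\Pi(x)\bigr)\quad\text{does not depend on }x\;.
\end{equation}

We apply It\^o's formula to a quadratic function of $\theta$ in order to replace $\Pi$ by $R_L$. The large velocity $v$ then appears only in a commutator, so the error is cubic in the vorticity. The balance relations for the Casimirs of the Euler equations bound such cubic terms by the \emph{local} intensity of the noise. If there were no condensate, then $\E\Pi$ would be constant at large scales by \eqref{e:momentum}, and it would also be close to $R$ wherever $q$ is small. Assumption~\ref{a:3} rules this out.

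Let us also say what is not proved. Our noises are not invariant under translations, and this is essential for the argument. We obtain a positive fraction of the injected energy, and we do not show that this fraction tends to one as $\nu\to0$, as Kraichnan's theory predicts. Finally, the statement about \emph{all} stationary solutions uses that the width of $D_L$ is fixed, although it may be any multiple of the forcing scale. On square tori we control all stationary solutions only when the amplitude of the noise decreases with $L$, see Theorem~\ref{t:square}.

\section{Bounds Uniform in the Length of the Torus}\label{s:bounds}

In this section and the next, Assumption~\ref{a:1} holds and $\omega$ is any stationary solution.

\subsection{Balance relations}

Since only wave vectors with $|\xi|\ge1$ are forced, the energy balance reads
\begin{equation}\label{e:energy}
\mean{\omega^2}=\eps:=\frac12\sum_j\|\nabla\Delta^{-1}G_j\|_2^2\le\frac{\sigma^2}2\;.
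\end{equation}
The next identity is a weighted form of the relations of Kuksin and Penrose \cite{KP05}.

\begin{lemma}\label{l:balance}
Let $\chi=\chi(x)$ be smooth and let $F\in C^2(\R)$, with $F''$ of polynomial growth. Then
\begin{equation}\label{e:balance}
\mean{\chi F''(\omega)|\nabla\omega|^2}=\tfrac12\mean{\chi F''(\omega)Q_L}+\mean{\chi_x\bigl(u_1F(\omega)-F'(\omega)\omega_x\bigr)}\;.
\end{equation}
\end{lemma}

\begin{proof}
Apply It\^o's formula to $\int\chi F(\omega)$, integrate by parts and use stationarity.
\end{proof}

Set $d_p(x)=\av{|\omega|^p|\nabla\omega|^2}$. Taking $\chi=1$ and $F''(s)=|s|^p$, we get from \eqref{e:energy} that
\begin{equation}\label{e:dp}
\mean{d_p}\le\sigma^{p+2}\;,\qquad p=0,1,2\;.
\end{equation}
These dissipation densities control all the nonlinear terms that we shall meet. To see this, let
\[
a(x)=\max_y\omega(x,y)-\min_y\omega(x,y)\;,\qquad b(x)=\max_y|\omega(x,y)|\;,
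\]
so that $|\theta|\le a\le2b$ and $|\Omega|\le b$. We write $\tau_hf(x)=f(x+h)$.

\begin{lemma}\label{l:products}
Let $p\in\{1,2\}$. Then $b^pa^2\le Cd_p$ pointwise. Moreover, let $\chi(x)\ge0$ be a possibly random weight whose Lipschitz constant is at most a deterministic number $\gamma$. If $|h_1|,|h_2|,|h_3|\le H$, then
\begin{equation}\label{e:products}
\mean{\chi\,(\tau_{h_1}b)^p\,\tau_{h_2}a\;\tau_{h_3}a}\le C(1+H)^3\bigl(\mean{\chi d_p}+\gamma\sigma^{p+2}\bigr)\;.
\end{equation}
\end{lemma}

\begin{proof}
The function $\Gamma(s)=s|s|^{p/2}$ satisfies
\begin{equation}\label{e:Gamma}
|\Gamma(s)-\Gamma(t)|\ge\tfrac12|s-t|\max(|s|,|t|)^{p/2}\;,
\end{equation}
and $\av{|\nabla\Gamma(\omega)|^2}\le4d_p$. Let $s$ and $t$ be the maximum and the minimum of $\omega(x,\cdot)$. The oscillation of $\Gamma(\omega)$ in $y$ is at most $Cd_p^{1/2}$, so \eqref{e:Gamma} gives $b^pa^2\le Cd_p$. In particular $a^{p+2}\le Cd_p$.

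Using \eqref{e:Gamma} in the $x$ direction, together with Jensen's inequality, we find
\[
|\tau_h\Omega-\Omega|^{p+2}\le C\av{|\tau_h\Gamma(\omega)-\Gamma(\omega)|^2}\le Ch\int_0^h\tau_sd_p\,ds\;.
\]
Since $\tau_hb\le b+\tau_ha+|\tau_h\Omega-\Omega|$, Young's inequality yields
\[
(\tau_hb)^pa^2\le C\Bigl(d_p+\tau_hd_p+h\int_0^h\tau_sd_p\,ds\Bigr)\;.
\]
Now bound $\tau_{h_2}a\,\tau_{h_3}a$ by $(\tau_{h_2}a)^2+(\tau_{h_3}a)^2$ and apply a translate of this inequality to each term. Only translates $\tau_sd_p$ with $|s|\le H$ occur, and $\mean{\chi\tau_sd_p}\le\mean{\chi d_p}+\gamma H\mean{d_p}$. We conclude by \eqref{e:dp}.
\end{proof}

\subsection{Locality of the fast modes}

Write $|f|_y=\av{|f|^2}^{1/2}$ and $\kappa(h)=e^{-|h|/2}$. Convolutions with $\kappa$ are taken over $\R$.

\begin{lemma}\label{l:kernel}
Let $T=\partial^\beta\Delta^{-j}$ with $1\le j\le3$ and $|\beta|\le2j-1$. If $\av f=0$ and $w=w(x)$, then
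\[
|Tf|_y\le C\,\kappa*|f|_y\;,\qquad|T(wf)-wTf|_y\le C\int_\R\kappa(h)\,|\tau_hw-w|\;\tau_h|f|_y\,dh\;.
\]
\end{lemma}

\begin{proof}
On the mode $e^{iny}$ with $n\neq0$, the operator $T$ is a convolution in $x$. By homogeneity its kernel is $|n|^{|\beta|+1-2j}k_\pm(|n|h)$, where the sign is that of $n$. Here $k_\pm$ is the inverse Fourier transform of a rational function that vanishes at infinity and has poles only at $\pm i$. Hence the kernel is bounded by $C\kappa(h)$, uniformly in $n$. Both claims follow from Minkowski's inequality and Parseval's identity in $y$.
\end{proof}

In particular,
\begin{equation}\label{e:pointwise}
|u'|_y\le C\kappa*a\;,\qquad|\Pi|\le C\kappa*a^2\;,\qquad|R_L|\le C\sigma^2\;.
\end{equation}

\begin{lemma}\label{l:tails}
One has $\mean{a^4}+\mean{\Pi^2}+\mean{\Omega^2}\le C\sigma^4$. Furthermore, for every $\lambda>0$,
\begin{equation}\label{e:tails}
\mean{a^4\mathbf 1_{a>8\lambda}}\le C\sigma^6(1+\lambda^{-2})\;.
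\end{equation}
\end{lemma}

\begin{proof}
The bound on $a$ follows from Lemma~\ref{l:products} and \eqref{e:dp}, and the bound on $\Pi$ then follows from \eqref{e:pointwise}. Multiplying \eqref{e:slow} by $v$ gives $\mean{\Omega^2}=\mean{\Omega\Pi}$, so that $\mean{\Omega^2}\le\mean{\Pi^2}$.

If $a(x)>8\lambda$, then the range of $\omega(x,\cdot)$ contains an interval of length $a/4$ on which $|s|-\lambda\ge a/8$. Therefore $a^2\le C\av{(|\omega|-\lambda)_+|\omega_y|}$. By the Cauchy--Schwarz inequality and \eqref{e:balance} with $\chi=1$ and $F''(s)=(|s|-\lambda)_+^2$,
\[
\mean{a^4\mathbf 1_{a>8\lambda}}\le C\sigma^2\mean{(|\omega|-\lambda)_+^2}\;.
\]
It remains to note that $(|\omega|-\lambda)_+\le|\Omega|+a^2/\lambda$.
\end{proof}

\section{Averaging of the Reynolds Stress}\label{s:stress}

\subsection{Elimination of the fast modes}

We call $\phi(t,x)$ a \emph{slow test function} with constant $\gamma$ if it is bounded, adapted and jointly stationary with $\omega$, if it is $C^1$ in $t$ with $\mean{\phi_t^2}<\infty$, and if it is $C^2$ in $x$ with $|\phi_x|+|\phi_{xx}|\le\gamma$. Smooth deterministic functions of $x$ are included.

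\begin{proposition}\label{p:stress}
For every slow test function $\phi$ with constant $\gamma$,
\[
\bigl|\mean{\phi(\Pi-R_L)}\bigr|\le C\mean{|\phi|d_1}+C\gamma(\sigma^2+\sigma^3)+C\sigma^2\mean{\phi_t^2}^{1/2}\;.
\]
\end{proposition}

\begin{proof}
As in \cite{BHP07}, we invert the Stokes dynamics on quadratic functions of the fast modes. Apply It\^o's formula to $\int\phi\,\theta\,M\theta$. Its gradient in $\theta$ is $\Psi=\phi M\theta+M(\phi\theta)$. Since $\av\Psi=0$, we may pair $\Psi$ with $d\omega$ in place of $d\theta$. Writing $u\cdot\nabla\omega=v\theta_y+u'\cdot\nabla\omega$ and using stationarity, we obtain
\begin{equation}\label{e:ito}
0=\mean{\phi R_L}+\mean{\Psi\Delta\theta}-\mean{\Psi v\theta_y}+\mean{\omega\,u'\cdot\nabla\Psi}+\mean{\phi_t\,\theta M\theta}\;.
\end{equation}
We consider the last four terms in turn.

\emph{The viscous term.} Let $\simeq$ denote equality up to $C\gamma\|\theta\|_2^2$. All wave vectors of $\theta$ satisfy $|\xi|\ge1$, and $2\Delta M\theta=-\Delta^{-1}\psi_{xy}$. Integrating by parts,
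\[
\int\Psi\Delta\theta\simeq2\int\phi\,\theta\,\Delta M\theta=-\int\phi\,\Delta\psi\,\Delta^{-1}\psi_{xy}\simeq-\int\phi\,\psi\,\psi_{xy}=-\int\phi\,\Pi\;.
\]
By \eqref{e:energy}, the expected error is at most $C\gamma\sigma^2$.

\emph{Transport by the slow velocity.} Let $T=M\partial_y$. Since $M$ is symmetric and $\phi$ and $v$ do not depend on $y$,
\[
\int\Psi v\theta_y=\int\phi\,\theta\,\bigl(T(v\theta)-vT\theta\bigr)\;.
\]
We have $|\tau_hv-v|\le|\int_0^h\tau_sb\,ds|$, so Lemma~\ref{l:kernel} gives
\[
\bigl|\mean{\Psi v\theta_y}\bigr|\le C\int_\R\kappa(h)\Bigl|\int_0^h\mean{|\phi|\,\tau_sb\;a\,\tau_ha}\,ds\Bigr|\,dh\;.
\]
By \eqref{e:products} this is at most $C\mean{|\phi|d_1}+C\gamma\sigma^3$. Note that the size of $v$ has played no role.

\emph{Transport by the fast velocity.} By Lemma~\ref{l:kernel},
\[
|\nabla\Psi|_y\le C\int_\R\kappa(h)\bigl(|\phi|+\gamma(1+|h|)\bigr)\tau_ha\,dh\;.
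\]
We insert this and \eqref{e:pointwise} into $|\av{\omega\,u'\cdot\nabla\Psi}|\le b\,|u'|_y|\nabla\Psi|_y$, and we apply \eqref{e:products} with the weights $|\phi|$ and $1$. The result is again $C\mean{|\phi|d_1}+C\gamma\sigma^3$.

\emph{The time derivative.} We have $|\av{\theta M\theta}|\le Ca\,(\kappa*a)$. By Lemma~\ref{l:tails}, the last term of \eqref{e:ito} is at most $C\sigma^2\mean{\phi_t^2}^{1/2}$ in absolute value.
\end{proof}

\subsection{The large scales for weak noise}

\begin{proof}[Proof of Theorem~\ref{t:weak}]
Fix a smooth even cut-off function that equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Let $J$ be the multiplier in $x$ obtained by evaluating it at $\xi_1/K$. Then $\partial_x^jJ$ is a convolution with a kernel of $L^1(\R)$ norm at most $CK^j$, for $j=0,1,2$. Put
\[
Y=J(\Omega-R_L+\bar R_L)\;.
\]
Since $P_{\le K}\omega=P_{\le K}\Omega$, it is enough to bound $\mean{Y^2}$. By Lemma~\ref{l:tails} and \eqref{e:pointwise} we already have $\mean{Y^2}\le C\sigma^4$.

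Multiplying \eqref{e:slow} by $J^2v$ gives $\mean{J(\Omega-\Pi)\,J\Omega}=0$, while \eqref{e:momentum} gives $\mean{J(\Omega-\Pi)\,J(R_L-\bar R_L)}=0$. Hence $\mean{J(\Omega-\Pi)\,Y}=0$. As $\int Y=0$, this means that
\begin{equation}\label{e:Y}
\mean{Y^2}=\mean{J(\Pi-R_L)\,Y}\;.
\end{equation}

Let $N=(\sigma+K)^{-1/4}\ge1$, $\lambda=N\sigma$ and $\Lambda=N^3\sigma^2$. Choose a smooth function $f$ with $0\le f'\le1$, $|f|\le2\Lambda$ and $f(s)=s$ for $|s|\le\Lambda$. We split the last factor in \eqref{e:Y} into $f(Y)$ and $Y-f(Y)$.

The first part contributes $\mean{\phi(\Pi-R_L)}$, where $\phi=Jf(Y)$. This is a slow test function with $|\phi|\le C\Lambda$ and $\gamma\le CK\Lambda$. By \eqref{e:slow} we have $Y_t=\partial_x^2J(\Omega-\Pi)$, so that $\mean{\phi_t^2}^{1/2}\le CK^2\sigma^2$. Proposition~\ref{p:stress} and \eqref{e:dp} bound this contribution by
\[
C\bigl(\Lambda\sigma^3+K\Lambda\sigma^2+K^2\sigma^4\bigr)\le CN^3(\sigma+K)\sigma^4=C\sigma^4/N\;.
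\]

For the second part we use $|Y-f(Y)|\le\min(|Y|,Y^2/\Lambda)$. By \eqref{e:pointwise} and \eqref{e:tails},
\[
|J(\Pi-R_L)|\le C\lambda^2+w\;,\qquad\text{with}\quad\mean{w^2}\le C\sigma^6(1+\lambda^{-2})\;.
\]
So this part contributes at most $C\lambda^2\sigma^4/\Lambda+C\sigma^5(1+\lambda^{-1})\le C\sigma^4/N$, as required.
\end{proof}

\section{The Inverse Cascade}\label{s:cascade}

We now drop the assumption that the noise is weak. The estimates have to be localised, because the flow may be strongly nonlinear on most of the torus.

\subsection{Solutions without a condensate}

\begin{proposition}\label{p:rigid}
There is an absolute constant $C_0$ with the following property. Let Assumptions~\ref{a:1} and~\ref{a:2} hold, and suppose that some sequence of stationary solutions with $L\to\infty$ satisfies $\mean{v^2}=o(L^2)$. Then there is $r\in\R$ such that
\[
|R(X)-r|\le C_0\bigl(q(X)^{3/2}+q(X)^2\bigr)\qquad\text{for all }X\in\T\;.
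\]
\end{proposition}

\begin{proof}
By Assumption~\ref{a:2}, $\sigma$ stays bounded. By Lemma~\ref{l:tails} we may pass to a subsequence along which $\mean\Pi$ converges, and we call the limit $r$. Fix a smooth function $\chi_0\ge0$ on $\T$, and put
\[
\chi(x)=\chi_0(x/L)\;,\qquad I_1=\int_\T\chi_0q\;,\qquad I_2=\int_\T\chi_0q^2\;,\qquad A=\limsup_{L\to\infty}\mean{\chi\omega^2}<\infty\;.
\]

We first apply \eqref{e:balance} with $F''(s)=|s|^p$ and $F(0)=F'(0)=0$, for $p=0,1$. Since $\av{u_1}=0$,
\[
|\av{u_1F(\omega)}|=\bigl|\av{u_1(F(\omega)-F(\Omega))}\bigr|\le Cb^{p+1}a\,(\kappa*a)\;.
\]
The mean of the right-hand side is bounded uniformly in $L$ by \eqref{e:products}. So is $\mean{|F'(\omega)\omega_x|}$, which is at most $\mean{\omega^2}^{1/2}\mean{d_{2p}}^{1/2}$. Hence the last term in \eqref{e:balance} is $\cO(1/L)$. By Assumption~\ref{a:2} and the Cauchy--Schwarz inequality,
\begin{equation}\label{e:local1}
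\limsup\mean{\chi d_0}\le I_1\;,\qquad\limsup\mean{\chi d_1}\le(I_2A)^{1/2}\;.
\end{equation}

Next we multiply \eqref{e:slow} by $\chi v$, which gives
\[
\mean{\chi\Omega^2}=\mean{\chi\Omega\Pi}-\mean{\chi_xv(\Omega-\Pi)}\;.
\]
The last term tends to zero, because $\chi_x=\cO(1/L)$ and $\mean{v^2}=o(L^2)$. By \eqref{e:pointwise} and \eqref{e:products}, the first term on the right is at most $C\mean{\chi d_1}+o(1)$. Poincar\'e's inequality in $y$ gives $\av{\theta^2}\le d_0$. Together with \eqref{e:local1} this shows that $A\le I_1+C(I_2A)^{1/2}$, and therefore $A\le C(I_1+I_2)$. Proposition~\ref{p:stress} with $\phi=\chi$ now yields
\begin{equation}\label{e:local2}
\limsup\bigl|\mean{\chi(\Pi-R_L)}\bigr|\le C\,I_2^{1/2}(I_1+I_2)^{1/2}\;.
\end{equation}

On the other hand, \eqref{e:momentum} says that $\E\Pi(x)=\E\Omega(x)+\mean\Pi$, and $\mean{\chi\Omega}=-\mean{\chi_xv}\to0$. So the left-hand side of \eqref{e:local2} equals $|\int_\T\chi_0(r-R)|$. The claim follows when $\chi_0$ approaches the Dirac mass at $X$.
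\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem~\ref{t:main}]
The conclusion of Proposition~\ref{p:rigid} contradicts Assumption~\ref{a:3}. Hence there are $c,L_0>0$ such that $\mean{|u|^2}\ge\mean{v^2}\ge2cL^2$ for every stationary solution with $L\ge L_0$. By \eqref{e:energy}, the wave vectors with $|\xi|>n/L$ contribute at most $\sigma^2L^2/n^2$. This is less than $cL^2$ for a suitable fixed $n$, which proves the first claim. Every non-zero wave vector has length at least $1/L$, so the second claim follows from \eqref{e:flux}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:third}]
The functions $\FF=\FF_L$ are non-decreasing and uniformly bounded on $(0,1)$. By Helly's theorem they converge pointwise along a subsequence to some $\FF_\infty$. Let $\eps_*=\FF_\infty(0+)$, which is at least $c$. Choose $K_L\to0$ so slowly that $\FF_L(K_L)\to\eps_*$, and set $\ell_L=K_L^{-1/2}$. The claim about the flux follows by monotonicity.

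For $S_3$ we use the K\'arm\'an--Howarth--Monin relation, as in \cite{BCPW20,Du23}. Write $u^h=u(\cdot+h)$. The nonlinearity contributes
\[
-\nabla_h\cdot\int(u\cdot u^h)\,\delta_hu=\tfrac12\nabla_h\cdot\int|\delta_hu|^2\delta_hu
\]
to the time derivative of $\int u\cdot u^h$. Let $\eps_\xi=\frac12\sum_j|\hat G_j(\xi)|^2/|\xi|^2$. Stationarity gives
\[
\nabla_h\cdot\mean{|\delta_hu|^2\delta_hu}=4\sum_\xi\bigl(\E|\hat\omega(\xi)|^2-\eps_\xi\bigr)\cos(\xi\cdot h)\;.
\]
Integrating over the disc $|h|\le\ell$, we find
\[
\frac{S_3(\ell)}{\ell}=2\sum_\xi\bigl(\E|\hat\omega(\xi)|^2-\eps_\xi\bigr)\,\mathcal J(\ell|\xi|)\;,
\]
where $\mathcal J(s)$ is the average of $\cos(sh_1)$ over the unit disc. The function $\mathcal J$ is continuous and bounded by $1$, with $\mathcal J(0)=1$ and $\mathcal J(\infty)=0$.

Let $\ell_0\le\ell\le\ell_L$. The terms with $|\xi|\le K_L$ contribute $2\eps_*+o(1)$. Those with $K_L<|\xi|\le\ell_0^{-1/2}$ contribute at most $2(\FF_\infty(\ell_0^{-1/2})-\eps_*)+o(1)$ in absolute value. The others contribute at most $4\eps\sup_{s\ge\sqrt{\ell_0}}|\mathcal J(s)|$. Letting $L\to\infty$ and then $\ell_0\to\infty$ completes the proof.
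\end{proof}

\section{Application: Two Modes Driven by the Same Noise}\label{s:appl}

\subsection{The long torus}

A general source of examples is a noise of the form
\[
\sum_{j=1}^N\mathrm{Re}\bigl[g_j(x/L)\,e^{ik_j\cdot\bx}\,dB_j\bigr]\;.
\]
Here the $g_j$ are smooth complex functions on $\T$, the $k_j\in\Z^2$ have a non-zero second component, and the $B_j$ are independent copies of $B$. By the commutator bound in Lemma~\ref{l:kernel}, Assumptions~\ref{a:1} and~\ref{a:2} hold with
\[
q=\sum_j|g_j|^2\;,\qquad R=\sum_jm(k_j)|g_j|^2\;.
\]
Suppose that all $k_j$ lie in the open first quadrant, and that the $g_j$ have a common zero without all vanishing identically. Then Assumption~\ref{a:3} holds at every amplitude, by Remark~\ref{r:ass}. The simplest case is the following.

\begin{theorem}
Consider \eqref{e:example} on $D_L$. For all $\nu,\alpha>0$, the conclusions of Theorem~\ref{t:main} and Corollary~\ref{c:third} hold, and in particular so does \eqref{e:intro1}. If $\alpha\nu^{-3/2}\le1/4$, then \eqref{e:intro2} holds for every stationary solution, with an absolute implied constant.
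\end{theorem}

\begin{proof}
By scaling we may take $\nu=1$. The noise is of the above form, with $N=1$, $k_1=(1,1)$ and $g_1(X)=\alpha(1+e^{iX})$. Since $g_1(\pi)=0$, the first claim follows. Moreover $\sigma=2\alpha$ and
\[
R_L(x)=\alpha^2\bigl(m(k)+m(k')\bigr)\bigl(1+\cos(x/L)\bigr)\;,\qquad m(k)+m(k')=-\tfrac18+\cO(1/L)\;.
\]
For $K\ge1/L$ we therefore have $\|P_{\le K}(R_L-\bar R_L)\|_2^2=\frac{\alpha^4}{128}(1+\cO(K))$. Theorem~\ref{t:weak}, the triangle inequality and \eqref{e:flux} give \eqref{e:intro2}.
\end{proof}

\subsection{The square torus}

On $(L\T)^2$ the slow modes interact with each other, and \eqref{e:slow} no longer describes them. We can still treat all stationary solutions if the amplitude is of order $1/L$. The Reynolds number of the large-scale flow is then of order $Z^2$, where $Z=\alpha L$ is arbitrary.

\begin{theorem}\label{t:square}
Consider \eqref{e:example} on $(L\T)^2$, with $\nu=1$ and $\alpha=Z/L$ for a fixed $Z>0$. For any stationary solutions, as $L\to\infty$,
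\[
\Bigl\|L\,P_{\le1/2}u+\frac{Z^2}8\bigl(0,\sin(x/L)\bigr)\Bigr\|_2\to0\quad\text{in probability,}
\]
while $L^2\mean{|u-P_{\le1/2}u|^2}\le2Z^2$. In particular, for every $\delta>0$ there is $Z$ such that the following holds for all large $L$. With probability at least $1-\delta$, the two modes $(\pm1/L,0)$ carry a fraction at least $1-\delta$ of the energy.
\end{theorem}

We use the following result of Marchioro \cite{Ma86}, in the form given in \cite{CFT88}. Consider the deterministic Navier--Stokes equations on $\T^2$ with unit viscosity and a steady force $U$ in the lowest eigenspace of the Stokes operator. Then the global attractor is $\{U\}$. Thus solutions converge to $U$ in $L^2$, uniformly for mean-zero initial data in bounded subsets of $L^2$.

\begin{proof}
The bound on the high modes is \eqref{e:energy}. The last assertion follows from the first two by Markov's inequality, so only the convergence has to be shown. Constants may now depend on $Z$.

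\emph{Step 1: the small scales.} Write $u=u^\flat+u^\sharp$, where $u^\flat$ is obtained from a smooth radial multiplier with values in $[0,1]$ that equals $1$ for $|\xi|\le1/8$ and vanishes for $|\xi|\ge1/4$. Then $u^\sharp=\int_{\R^2}\mathcal K(h)\,\delta_h\omega\,dh$, for an odd kernel with $|\mathcal K(h)|\le C|h|^{-1}(1+|h|)^{-5}$. The bound \eqref{e:dp} holds on the square torus with the same proof. With \eqref{e:Gamma} it gives $\mean{|\delta_h\omega|^4}\le C|h|^2\alpha^4$. Hence
\begin{equation}\label{e:sharp}
\mean{|u^\sharp|^4}\le CL^{-4}\;.
\end{equation}

\emph{Step 2: the large scales.} Let $\rho$ be a smooth radial multiplier with values in $[0,1]$ that equals $1$ for $|\xi|\le1/2$ and vanishes for $|\xi|\ge1$. Put $\mathcal E=\int u\cdot\rho u$ and $\mathcal D=\int\nabla u:\nabla\rho u$. The noise is annihilated by $\rho$, so
\[
\tfrac12\dot{\mathcal E}+\mathcal D=-\mathcal T(u,u,u)\;,\qquad\mathcal T(f_1,f_2,f_3)=\int(f_1\cdot\nabla f_2)\cdot\rho f_3\;.
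\]
Expand each argument as $u^\flat+u^\sharp$. In the terms with at least two factors $u^\flat$, only wave vectors with $|\xi|\le1/2$ occur. There $\rho$ is the identity, and these terms cancel by antisymmetry.

Since $\|\nabla u^\flat\|_2^2$ and $\|\nabla\rho u\|_2^2$ are at most $\mathcal D$, both $\mathcal T(u^\sharp,u^\sharp,u)$ and $\mathcal T(u^\sharp,u^\flat,u^\sharp)$ are bounded by $C\|u^\sharp\|_4^2\mathcal D^{1/2}$. The remaining term is a commutator. If $\check\rho$ is the kernel of $\rho$, then symmetrisation gives
\[
\mathcal T(u^\flat,u^\sharp,u^\sharp)=-\frac12\int_{\R^2}\nabla\check\rho(h)\cdot\int\delta_hu^\flat\,\bigl(u^\sharp\cdot u^\sharp(\cdot+h)\bigr)\,dh\;,
\]
which obeys the same bound. We conclude that $\dot{\mathcal E}+\mathcal D\le C\|u^\sharp\|_4^4$. By stationarity and \eqref{e:sharp}, $\E\mathcal D\le CL^{-4}$. In particular $\mean{|P_{\le1/2}u-u^\flat|^2}\le CL^{-4}$, so it suffices to consider $u^\flat$.

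From now on we replace $u$ by the field $Lu(L^2t,L\bx)$ on $\T^2$, and we keep the same notation. It solves the equation with unit viscosity and noise amplitude $ZL^2$. The bounds above, together with Poincar\'e's inequality, give
\begin{equation}\label{e:apriori}
\E\|u^\sharp\|_4^4+\E\|\nabla u^\flat\|_2^2\le C\;,\qquad\E\sup_{t\le T}\|u^\flat(t)\|_2^2\le C(1+T)\;.
\end{equation}

\emph{Step 3: the stress.} Let $z$ solve the Stokes equation with the same noise and $z(0)=0$. It is Gaussian, with $\E\|z\|_2^4\le C$. The wave vectors of $u^\sharp-z$ satisfy $|\xi|\ge L/8$, and $\E\|u\|_4^2\le C$ by \eqref{e:apriori}. Duhamel's formula gives, for some $c>0$,
\[
\E\|(u^\sharp-z)(t)\|_2\le Ce^{-cL^2t}+C\int_0^ts^{-1/2}e^{-cL^2s}\,ds\longrightarrow0\qquad(t>0)\;.
\]
Since fourth moments are bounded, $u^\sharp\otimes u^\sharp-z\otimes z\to0$ in mean in $L^1([0,T]\times\T^2)$.

The vorticity of $z$ is $\mathrm{Re}\sum_{j=0,1}A_je^{i\xi_j\cdot\bx}$, where $\xi_j=(L+j,L)$ and $dA_j=-|\xi_j|^2A_j\,dt+ZL^2dB$. Against a fixed trigonometric polynomial, and for large $L$, the tensor $z\otimes z$ acts as
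\[
\frac12\,\mathrm{Re}\sum_{j,j'=0,1}A_j\bar A_{j'}\,\frac{\xi_j^\perp\otimes\xi_{j'}^\perp}{|\xi_j|^2|\xi_{j'}|^2}\,e^{i(j-j')x}\;.
\]
The mean of $L^{-2}A_j\bar A_{j'}(t)$ is bounded and tends to $Z^2/2$ for $t>0$. By Wick's formula, its covariance at times $s$ and $t$ is at most $Ce^{-cL^2|t-s|}$. After integration in time against a bounded function, this expression therefore converges in mean square to
\[
\Sigma=\tfrac18Z^2(1+\cos x)\,(-1,1)\otimes(-1,1)\;.
\]
The divergence-free part of $-\operatorname{div}\Sigma$ is $U=-\frac18Z^2(0,\sin x)$, which lies in the lowest eigenspace.

\emph{Step 4: the limit.} Test the equation with a divergence-free trigonometric polynomial multiplied by a function in $C_c^\infty(0,T)$. In the mixed terms $u^\flat\otimes u^\sharp$ and $u^\sharp\otimes u^\flat$, only wave vectors of $u^\flat$ with $|\xi|\ge L/9$ contribute. These terms are thus bounded by a multiple of $L^{-1}\|\nabla u^\flat\|_2\|u^\sharp\|_2$. So $u^\flat$ satisfies the weak form of the Navier--Stokes equations with force $U$, up to an error that tends to zero in mean.

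By \eqref{e:apriori}, $u^\flat$ is bounded in mean in $L^2(0,T;H^1)$, and each of its Fourier coefficients is bounded in mean in $W^{1,1}(0,T)$. Its laws are therefore tight in $L^2(0,T;L^2)$. Any limit $w$ lies almost surely in $L^\infty(0,T;L^2)\cap L^2(0,T;H^1)$ and is a weak solution with force $U$. In two dimensions such a solution is a trajectory of the Navier--Stokes semigroup. Moreover $\E\int_0^1\|w\|_2^2\,dt\le C$, with $C$ independent of $T$.

Let $\eta>0$. With probability at least $1-\eta$, there is a time in $(0,1)$ at which $\|w\|_2^2\le C/\eta$. By Marchioro's theorem we can choose $T$, depending only on $\eta$ and $Z$, so that $\|w-U\|_2\le\eta$ on $[T-1,T]$ in this event. By stationarity,
\[
\limsup_{L\to\infty}\E\min\bigl(1,\|u^\flat-U\|_2\bigr)=\limsup_{L\to\infty}\E\int_{T-1}^T\min\bigl(1,\|u^\flat(t)-U\|_2\bigr)\,dt\le2\eta\;.
\]
Since $\eta$ was arbitrary, this completes the proof.
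\end{proof}

\end{document}
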